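# Effective localization for quantum Hamiltonian reductions in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stadnik reduced derived localization for a quantum Hamiltonian reduction to finitely many homological tests. For a linear action of any connected reductive group, we prove that derived localization holds outside an explicit finite set of hyperplanes, in characteristic zero and above an explicit prime. We deduce an explicit abelian localization theorem, and a polynomial bound on the characteristic for Nakajima varieties of arbitrary quivers. We also extend Stadnik's criterion to all conical symplectic resolutions, which proves a conjecture of Losev.

## 1. Introduction

### 1.1 Setting

We work in two settings.

**(C)** $X\to\operatorname{Spec}B$ is a conical symplectic resolution over $\mathbb C$, and $\lambda\in H^2(X,\mathbb C)$. We fix a globally generated ample line bundle $L_\delta$.

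**(H)** $k$ is algebraically closed of characteristic $p\ge0$, and $G$ is a connected reductive group with a representation $V$. Put $W=T^*V$, with moment map $\mu$. We fix a character $\delta$ such that $G$ acts scheme-theoretically freely on the nonempty locus $\mu^{-1}(0)^{\delta\text{-ss}}$. Put $X=\mu^{-1}(0)^{\delta\text{-ss}}/G$ and $B=k[W]^G$, and let $\lambda\in(\mathfrak g^*)^G$. Functions of weight $\chi$ define a line bundle $L_\chi$ on $X$.

In both settings, $\mathcal A_\lambda$ is the quantization of $X$ with parameter $\lambda$, and $U_\lambda=\Gamma(\mathcal A_\lambda)$. We write $\mathcal A_\lambda(\chi)$ for the $(\mathcal A_{\lambda+\chi},\mathcal A_\lambda)$-bimodule quantizing $L_\chi$, and $\langle\mathcal A_\lambda\rangle$ for the thick subcategory generated by $\mathcal A_\lambda$. Set
$$\dim X=2d\ge2,\qquad \ell=d^2+d+1.$$

*Derived localization* means that $R\Gamma$ and $\mathrm{Loc}=\mathcal A_\lambda\otimes^L_{U_\lambda}-$ are inverse equivalences between $D^b(\operatorname{Coh}\mathcal A_\lambda)$ and $D^b(U_\lambda\text{-mod})$. *Abelian localization* means that $\Gamma$ is an equivalence.

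### 1.2 Previous results

- Stadnik [St] treats reductions of cotangent bundles of smooth affine varieties, for integral $\lambda$ and under cohomological assumptions. His main theorem says that derived localization is equivalent to $\mathcal A_\lambda(a\delta)\in\langle\mathcal A_\lambda\rangle$ for finitely many specified $a$. For tori, he finds an integral $\lambda$ passing these tests once $p$ exceeds a bound exponential in $d$.
- McGerty and Nevins [MN2] give an effective condition for *exactness* of $\Gamma$ in characteristic zero. It does not ensure that $\Gamma$ is an equivalence.
- Braden, Proudfoot and Webster [BPW] prove abelian localization at $\lambda+a\delta$ for unspecified large $a$. Losev [L1] proves, assuming conical slices, that derived localization holds off finitely many hyperplanes. He notes in [L2, §1.4] that the method gives no estimate of their number.
- Precise results are known for special families. These include flag varieties, Hilbert schemes, hypertoric varieties, and quivers of finite and affine type A; see [L2, §1.4], and [BMR, BFG, MW] in positive characteristic.
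- Losev [L2, Conjecture 1.3.1] conjectures that, in setting (C), derived localization is equivalent to finite global dimension of $U_\lambda$. This is known for reductions satisfying the hypotheses of [MN1], and when $X$ has a tilting generator with a line bundle summand [L2]. These cases cover most known examples.

### 1.3 New results

In setting (H), fix a maximal torus $T$, and let $\omega_i$ be the weights of $V$, with multiplicity. The nonzero weights of $V\oplus\mathfrak g$ define a hyperplane arrangement in $X_*(T)_{\mathbb R}$. Its faces are pointed cones, since $V$ is faithful.

Let $\mathfrak B$ be the finite set of primitive cocharacters $\beta$ that generate a one-dimensional face and satisfy $\delta_\beta:=\langle\beta,\delta\rangle>0$. Put
$$\eta_\beta^\pm=\sum_i\max(0,\pm\langle\beta,\omega_i\rangle),\qquad g_\beta=\sum_{\text{roots }\alpha}\max(0,\langle\beta,\alpha\rangle),$$
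$$p_0=\sum_i|\langle2\rho^\vee,\omega_i\rangle|+\sum_{\text{roots }\alpha}|\langle2\rho^\vee,\alpha\rangle|.$$

Call $\delta$ *admissible* if $L_\delta$ is globally generated and, when $p>0$, we have $\delta_\beta>2g_\beta-\eta^+_\beta-\eta^-_\beta$ for all $\beta\in\mathfrak B$. This is arranged by replacing $\delta$ with a multiple, which changes neither $X$ nor $\mathcal A_\lambda$. If semi-invariants of weight $m\delta$ cut out the unstable locus, as in [St], then $L_{m\delta}$ is globally generated.

All intervals below are intervals of integers. The notation $\lambda(\beta)\notin I$ means that $\lambda(d\beta(1))$ is not in the image of $I$ in $k$.

**Theorem A.** *In setting (H), let $\delta$ be admissible, and assume $p=0$ or $p>p_0$.*

1. *Suppose that, for all $\beta\in\mathfrak B$,*
$$\lambda(\beta)\notin I_\beta:=[\,\eta_\beta^+-g_\beta-\ell\delta_\beta,\ \ g_\beta-\eta_\beta^-+\ell\delta_\beta\,].\tag{1}$$
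*Then derived localization holds and $\operatorname{gl.dim}U_\lambda\le4d$.*
2. *If $p=0$ and $\lambda(\beta)\notin(-\infty,\ g_\beta-\eta^-_\beta+d\,\delta_\beta]$ for all $\beta\in\mathfrak B$, then abelian localization holds.*

We do not assume integrality of $\lambda$, flatness of $\mu$, or any vanishing of cohomology. For $T^*\mathbb P^d$, take all $\omega_i=-1$ and $\delta=1$. Part 2 then reads $\lambda\notin\mathbb Z_{<0}$, which is the exact Beilinson–Bernstein condition.

**Corollary B.**

1. *(One test suffices.) Let $\delta$ and $p$ be as in Theorem A, and assume $H^{>0}(\mathcal A_\lambda)=0$. Choose any character $\chi$ such that $\lambda+\chi$ satisfies (1). Then derived localization holds at $\lambda$ if and only if $\mathcal A_\lambda(\chi)\in\langle\mathcal A_\lambda\rangle$.*
2. *(All reductive groups.) Let $\delta$ be admissible and put $J=\max\delta_\beta$. If $p>p_0$ and $p>(\ell+1+\max g_\beta)J(J+1)$, then derived localization holds at some integral weight.*
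3. *(All quivers.) Let $X$ be a Nakajima variety of any quiver, with dimension vector $v$ and stability $\prod_i\det$. Put $n=|v|=\sum v_i$, and let $\alpha$ range over the vectors $0<\alpha\le v$.*
   - *If $p=0$, derived localization holds unless some $\alpha\cdot\lambda$ is an integer of absolute value at most $(d^2+d+n)|\alpha|$.*
   - *If $p=0$, abelian localization holds unless some $\alpha\cdot\lambda$ is an integer at most $(d+n-1)|\alpha|$.*
   - *If $p>n^2(n+1)(2\ell+1)$, derived localization holds at some integral weight.*
4. *(Tori.) In Stadnik's hypertoric theorem, with $n=\dim V$, $s=\dim G$ and his constant $N$, it suffices that $p>(\ell+1)sN(sN+1)$. His bound is $2\binom ns\binom n{s-1}\big(2\binom n{s-1}N+1\big)^{n-s+1}$.*

**Theorem C.** *In setting (C), the following are equivalent for every $\lambda$.*

1. *Derived localization holds.*
2. *$U_\lambda$ has finite global dimension.*
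3. *The right $U_\lambda$-modules $\Gamma(\mathcal A_\lambda(a\delta))$, $1\le a\le\ell$, have finite projective dimension.*
4. *$\mathcal A_\lambda(a\delta)\in\langle\mathcal A_\lambda\rangle$ for $1\le a\le\ell$.*

*In particular, [L2, Conjecture 1.3.1] holds.*

The main new ingredient is the following vanishing theorem.

**Theorem D.** *In setting (H), assume $p=0$ or $p>p_0$. For a character $\chi$, put*
$$E_\beta(\chi)=[\,\eta^+_\beta-g_\beta,\ \ g_\beta-\eta^-_\beta-\langle\beta,\chi\rangle\,].$$
*If $\lambda(\beta)\notin E_\beta(\chi)$ for all $\beta\in\mathfrak B$, then $H^{>0}(X,\mathcal A_\lambda(\chi))=0$. If all $E_\beta(\chi)$ are empty, then also $H^{>0}(X,L_\chi)=0$.*

Like [MN2], the proof follows Teleman's use of the instability stratification [T]. Here the excluded sets are finite intervals, so the statement has content modulo $p$.

We do not determine the exact locus where localization fails, so we do not settle [L2, Conjectures 1.3.2 and 1.3.4]. The explicit bounds concern linear actions only.

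## 2. Filtered preliminaries

We recall the construction in setting (H). Let $x_i,y_i$ be the coordinates on $W=V\oplus V^*$, of weights $-\omega_i,\omega_i$. Normal ordering $x^ay^c\mapsto x^a(\hbar\partial)^c$ identifies $k[W][\hbar]$ with the homogenized Weyl algebra, $G$-equivariantly. The product extends to $\mathcal O_W[[\hbar]]$.

Let $\Phi(\xi)$ be the vector field by which $\xi\in\mathfrak g$ acts on $k[V]$. On $W^{ss}$, divide by the left ideal generated by all $\hbar(\Phi(\xi)-\lambda(\xi))$, and take sections of weight $\chi$. This gives a flat deformation $\mathcal A^\hbar_\lambda(\chi)$ of $L_\chi$.

Give $x_i$, $y_i$ and $\hbar^{1/2}$ degree one. On $\mathbb G_m$-stable open sets, $\mathcal A_\lambda(\chi)$ is the degree-zero part of $\mathcal A^\hbar_\lambda(\chi)[\hbar^{\pm1/2}]$. It is a complete filtered sheaf with associated graded $L_\chi$.

If $p>0$ and $\lambda$ is integral, the construction also works without completion. It gives a graded coherent algebra on $X^{(1)}\times\mathbb A^1$, whose fibre at $1$ is the algebra used in [St]. The graded Grothendieck existence theorem identifies graded coherent modules, and their cohomology, before and after completion. So our categories agree with those of [St].

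In both settings, $X$ is projective over $\operatorname{Spec}B$, with fibres of dimension at most $d$. Indeed, the central fibre is covered by Białynicki-Birula cells with nonpositive tangent weights. These have dimension at most $d$, because the symplectic form has positive weight. Semicontinuity and the contracting action handle the other fibres.

We use the following standard facts about good filtrations; see [BPW, §§4–5] and [BL, §2]. Their proofs do not depend on the characteristic.

**(F1)** A coherent module $M$ has a good filtration, and $\operatorname{gr}M$ is coherent. A filtered map that is surjective on $\operatorname{gr}$ is strictly surjective. The bimodules $\mathcal A_\lambda(\chi)$ are invertible and multiplicative in $\chi$. We write $M(\chi)=\mathcal A_\lambda(\chi)\otimes M$.

**(F2)** There is a spectral sequence $\operatorname{Ext}^*(\operatorname{gr}M,\operatorname{gr}M')\Rightarrow\operatorname{Ext}^*(M,M')$. It converges because its first page is bounded below in internal degree. In particular:

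- $\operatorname{Ext}^i(M,M')=0$ for $i>3d$, and for $i>d$ if $\operatorname{gr}M$ is locally free.
- Homogeneous sections of $\operatorname{gr}M$ lift to $M$ if $H^1(\operatorname{gr}M)=0$.

Elements of $B$ lift to $U_\lambda$; in (H), use normal ordering. So the spectral sequence for $H^*(M)$ consists of finitely generated $B$-modules and stabilizes. Hence $U_\lambda$ is noetherian and each $H^i(M)$ is finitely generated.

**(F3)** For $j\gg0$, the module $M(j\delta)$ is globally generated and has no higher cohomology. Ext groups of coherent modules agree with those computed in $D^b(\operatorname{Coh})$.

## 3. Finite criteria

In this section, assume that $L=L_\delta$ is globally generated and that
$$H^{>0}(X,L^a)=0\quad\text{for all }a\ge1.\tag{2}$$
In characteristic zero, (2) is relative Kodaira vanishing, since $K_X$ is trivial. For $p>p_0$ and admissible $\delta$, it follows from Theorem D, whose proof does not use this section.

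Write $\mathcal A=\mathcal A_\lambda$ and $U=U_\lambda$. Let $R_a$ be the right module $\mathcal A_\lambda(a\delta)$, and $R_a^\vee$ its dual left module.

**Lemma 1.** *For every $a$, there is an exact sequence*
$$0\to K_{d+1}\to F_d\to\dots\to F_0\to R_a\to0,$$
*where $F_j$ is a finite sum of copies of $R_{a-b_j}$, with $b_0=1$ and $1\le b_j\le\ell+1$.*

*Proof.* By twisting, we may assume $a=1$. Call a coherent sheaf $E$ *$s$-regular* if $H^i(E\otimes L^{s-i})=0$ for all $i>0$. Mumford's lemma [La, 1.8.5, 1.8.24] then gives three conclusions: $E$ is $(s+1)$-regular, $E\otimes L^s$ is globally generated, and the map
$$H^0(E\otimes L^s)\otimes H^0(L^m)\to H^0(E\otimes L^{s+m})$$
is surjective for $m\ge0$.

By (2), homogeneous generating sections of $L$ lift. They give a strict surjection $F_0\to R_1$, with $F_0$ free and kernel $K_1$. The sheaf $\operatorname{gr}K_1$ has a Koszul resolution whose $j$-th term, for $j\ge0$, is a sum of copies of $L^{-1-j}$. By (2) and the vanishing of cohomology above degree $d$, it is $(d+2)$-regular.

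Suppose $\operatorname{gr}K_j$ is $s$-regular. Lift homogeneous generators of the $B$-module $H^0(\operatorname{gr}K_j\otimes L^s)$. This gives a strict surjection $F_j\to K_j$ from a sum of copies of $R_{-s}$. Call its kernel $K_{j+1}$.

Then $\operatorname{gr}K_{j+1}$ is $(s+d+1)$-regular. This follows from the long exact sequence, using $H^i(L^{d+1-i})=0$, together with regularity of $\operatorname{gr}K_j$ for $i\ge2$ and surjectivity of multiplication for $i=1$.

So we may take $b_j=j(d+1)+2$ for $j\ge1$. In particular $b_d=\ell+1$. ∎

**Proposition 2.** *Assume $H^{>0}(\mathcal A)=0$. The following are equivalent, and imply $\operatorname{gl.dim}U\le4d$.*

- *(a) Derived localization holds.*
- *(b) $\langle\mathcal A\rangle=D^b(\operatorname{Coh}\mathcal A)$.*
- *(c) $R_a\in\langle\mathcal A\rangle$ for $1\le a\le\ell$.*

*Proof.* Since $R\Gamma$ has finite cohomological dimension, $R\Gamma\circ\mathrm{Loc}=\mathrm{id}$ on $D^-(U\text{-mod})$. For $M\in D^-(\operatorname{Coh}\mathcal A)$ and fixed $i$, (F3) gives
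$$\operatorname{Hom}(R_j^\vee,M[i])=\Gamma(\mathcal H^i(M)(j\delta))\quad\text{for }j\gg0.\tag{3}$$
These groups therefore detect $\mathcal H^i(M)$.

Assume (c). Since $\operatorname{Ext}^{d+1}(R_a,K_{d+1})=0$, the module $R_a$ is a summand of the complex $F_d\to\dots\to F_0$. By induction, $R_j\in\langle\mathcal A\rangle$ for all $j\ge0$. The same holds for $R_j^\vee$ by duality.

Under either (a) or (c), every finitely generated $U$-module $N$ thus satisfies
$$\operatorname{Hom}(R_j^\vee,\mathrm{Loc}\,N[i])=\operatorname{Hom}(R\Gamma R_j^\vee,N[i])\qquad(j\ge0).$$
The right side vanishes for $i<-d$. By (3), $\mathrm{Loc}\,N$ lies in degrees $[-d,0]$.

Under (c), formula (3) also shows that $R\Gamma$ kills no nonzero object. So the counit is an isomorphism, and (a) holds.

Under (a), the bound on $\mathrm{Loc}$ and (F2) give $\operatorname{Ext}^i_U(N,N')=0$ for $i>4d$. Hence $\operatorname{gl.dim}U\le4d$, and (b) follows. Finally, (b) implies (c) by duality. ∎

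**Proposition 3.** *If $\operatorname{Ext}^{>0}(R_a,R_{a'})=0$ for all $a,a'\in[-\ell,\ell]$, then the conditions of Proposition 2 hold.*

*Proof.* The case $a=a'=0$ gives $H^{>0}(\mathcal A)=0$. Let $1\le a\le\ell$. In Lemma 1, we have $\operatorname{Ext}^j(R_a,F_j)=0$ for $1\le j\le d$. Hence
$$\operatorname{Ext}^1(R_a,K_1)\hookrightarrow\operatorname{Ext}^2(R_a,K_2)\hookrightarrow\dots\hookrightarrow\operatorname{Ext}^{d+1}(R_a,K_{d+1})=0.$$
So $R_a$ is a summand of a sum of copies of $R_{a-1}$. Induction gives (c). ∎

**Proposition 4.** *Suppose that coherent $\mathcal A_{\lambda-a\delta}$-modules have no higher cohomology for $a=0,\dots,d$. Then abelian localization holds at $\lambda$.*

*Proof.* The object $\mathcal A$ is projective. It suffices to show that $\Gamma(M)=0$ forces $M=0$.

Lifted generating sections of $L$ give a locally split injection of right modules $\mathcal A_{\lambda-\delta}\to\mathcal A_{\lambda-\delta}(\delta)^{\oplus m}$. So $M(-\delta)$ embeds in $M^{\oplus m}$ as a sheaf. If $\Gamma(M)=0$, iteration gives $\Gamma(M(-a\delta))=0$ for all $a\ge0$. Therefore $R\Gamma(M(-a\delta))=0$ for $0\le a\le d$.

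Suppose $M\ne0$. Let $\mathfrak q\in\operatorname{Spec}B$ be a generic point of the image of $\operatorname{Supp}\operatorname{gr}M$. The Hilbert polynomial
$$h(a)=\sum_i(-1)^i\operatorname{length}H^i(X,\operatorname{gr}M\otimes L^a)_{\mathfrak q}$$
has degree at most $d$ and is positive for $a\gg0$. The spectral sequence of (F2) preserves this alternating sum. So $h$ vanishes at $0,-1,\dots,-d$, a contradiction. ∎

### Proof of Theorem C

Proposition 2 gives $4\Rightarrow1\Rightarrow2$, and $2\Rightarrow3$ is clear. For $3\Rightarrow4$ we use Grothendieck duality, an idea from [BMR, MN1].

We claim that, for every bounded coherent complex $M$ of right modules, the natural map
$$R\operatorname{Hom}_{\mathcal A}(M,\mathcal A)\to R\operatorname{Hom}_U(R\Gamma M,U)\tag{4}$$
is an isomorphism.

It suffices to treat a module $M$. Choose a good filtration and form the analogous map for the graded Rees objects, with Rees parameter $t$. Its derived reduction modulo $t$ is
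$$R\operatorname{Hom}_X(\operatorname{gr}M,\mathcal O_X)\to R\operatorname{Hom}_B(R\Gamma\operatorname{gr}M,B).$$
This is an isomorphism by Grothendieck duality. Indeed, $X$ is a crepant resolution of a Gorenstein variety with rational singularities, so the relative dualizing complex is $\mathcal O_X$ and the trace $R\Gamma\mathcal O_X\to B$ is an isomorphism.

Thus $t$ acts bijectively on the cohomology of the cone of the Rees map. Each cohomology group of its source and target is finitely generated over the Rees algebra of $U$, so is bounded below in internal degree. The cone therefore vanishes. Setting $t=1$ proves the claim.

Now assume 3, and let $1\le a\le\ell$. By (2), $R\Gamma R_a=\Gamma R_a\ne0$. Hence $E=\mathrm{Loc}\,R\Gamma R_a$ is a nonzero object of $\langle\mathcal A\rangle$. In the triangle $E\to R_a\to M\to E[1]$, we have $R\Gamma M=0$. By (4), the last arrow is zero, so $R_a\cong E\oplus M$. Since $\operatorname{End}(R_a)=U_{\lambda+a\delta}$ is a domain, $M=0$. ∎

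## 4. Proof of Theorem D

Fix $\lambda$ and $\chi$ satisfying the hypothesis. Call a complex of $k[\hbar]$-modules *negligible* if each of its cohomology groups is killed by some power of $\hbar$.

### Step 1. The reduction complex

Write $\Phi(\xi)=\sum c_{ij}x_i\partial_j$. In normal ordering, right multiplication by $\hbar(\Phi(\xi)-\lambda(\xi))$ is the first-order operator
$$r(\xi)=\sum c_{ij}\,y_j\Big(x_i+\hbar\frac{\partial}{\partial y_i}\Big)-\hbar\lambda(\xi).$$

Let $\mathcal N$ be a quasi-coherent sheaf with flat connection on an open set $O\subset W$. These operators define a Chevalley–Eilenberg complex
$$C(\mathcal N)=\mathcal N[\hbar]\otimes\Lambda^\bullet\mathfrak g,$$
with $\Lambda^j$ in degree $-j$ and the Lie bracket scaled by $\hbar$. By Cartan's formula, wedging with $\xi$ is a null-homotopy of
$$\theta(\xi)=r(\xi)\otimes1-\hbar\otimes\operatorname{ad}\xi.$$

When $O$ and $\mathcal N$ are $G$-equivariant, so is the complex. We denote its twisted equivariant hypercohomology by
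$$\mathbf H(O,\mathcal N)=R\Gamma_G(O,C(\mathcal N)\otimes\chi^{-1}).$$

### Step 2. The ambient space

**Lemma 5.** *$\mathbf H(W,\mathcal O)$ has no cohomology in positive degrees.*

*Proof.* It suffices to show that $H^{>0}(G,k[W]\otimes\Lambda^j\mathfrak g\otimes\chi^{-1})=0$. This is clear for $p=0$.

For $p>p_0$, we use an argument of Andersen and Jantzen [AJ]. Modules with a good filtration have no higher cohomology. They are closed under tensor products and under cokernels of injections [J, II.4].

Every dominant weight $\nu$ of $\Lambda V$, $\Lambda V^*$ or $\Lambda\mathfrak g$ satisfies
$$\langle\alpha^\vee,\nu+\rho\rangle\le\langle2\rho^\vee,\nu+\rho\rangle\le p_0<p$$
for all positive roots $\alpha$. So the composition factors of these modules are induced modules [J, II.5.6], and the modules have good filtrations.

The exact Koszul complexes
$$0\to\Lambda^mV\to\dots\to S^{m-1}V\otimes V\to S^mV\to0$$
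show inductively that each $S^mV$ has a good filtration. The same holds for $V^*$. The lemma follows by taking tensor products. ∎

### Step 3. The strata

Fix a Weyl-invariant rational inner product on cocharacters. For unstable $w\in W$, let $m(w)$ be the maximum of $\langle\gamma,\delta\rangle/\|\gamma\|$ over the $\gamma$ for which $\lim_{s\to0}\gamma(s)w$ exists.

By Kempf's theorem [K], the primitive maximizers define a single parabolic subgroup $P(w)$. This subgroup contains the $k$-points of the stabilizer of $w$, and each of its maximal tori contains exactly one primitive maximizer.

The conjugacy class of the maximizer divides the unstable locus into finitely many strata. The sets $\{m\ge c\}$ are closed, being finite unions of sets $G\cdot W^{\gamma\ge0}$. Remove the strata one at a time, in order of decreasing $m$. At each stage, we have a $G$-stable open set $O$ and a closed stratum $S\subset O$.

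Let $\gamma\in X_*(T)$ be a maximizer for $S$. Let $P$ be its parabolic, with Lie algebra $\mathfrak p=\mathfrak g^{\gamma\ge0}$. Put
$$Y=W^{\gamma\ge0},\qquad Y^\circ=Y\cap O,\qquad Z^\circ=W^{\gamma=0}\cap O.$$

The next lemma is standard in characteristic zero. For the separability argument, compare [IMP].

**Lemma 6.** *We have $Y^\circ=Z^\circ\times W^{\gamma>0}$. The map $G\times_PY^\circ\to O$ is a closed immersion with image $S$.*

*Proof.* Let $w\in Y$ have limit $z$ under $\gamma$. By closedness, $m(z)\ge m(w)$. So $z\in Z^\circ$ implies $w\in Y^\circ$.

Conversely, suppose $w\in Y^\circ$ and $m(z)>m(w)$. Since $\gamma$ fixes $z$, some maximizer $\gamma'$ for $z$ commutes with $\gamma$. For small rational $\epsilon>0$, the point $w$ has a limit under $\gamma+\epsilon\gamma'$. The triangle inequality shows that the normalized pairing of this cocharacter with $\delta$ exceeds $m(w)$, a contradiction.

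The map $G\times_PY^\circ\to O$ is proper, and it is injective on points by Kempf's theorem. It remains to show that the action map $\mathfrak g/\mathfrak p\to W/Y$ is injective at each point of $Y^\circ$. This condition is open and $\gamma$-invariant, so we may check it at $z\in Z^\circ$. That is, we must show that $\xi\in\mathfrak g^{\gamma<0}$ and $\xi z=0$ imply $\xi=0$.

Choose a Borel subgroup containing $T$ whose nilradical $\mathfrak n$ contains $\mathfrak g^{\gamma<0}$. Our $p$ is zero or at least the Coxeter number. So there is a $T$-equivariant isomorphism $\exp$ from $\mathfrak n$ to the unipotent radical, with identity differential, that sends lines to one-parameter subgroups [Se].

By equivariance, a matrix entry of $\exp(s\xi)$ from weight $\omega$ to weight $\omega'$ of $V$ or $V^*$ has degree at most $\langle\rho^\vee,\omega'-\omega\rangle\le p_0$ in $s$. The equation $\frac d{ds}\exp(s\xi)=\xi\exp(s\xi)$ then shows that $\exp(s\xi)$ acts on $W$ as $\sum_{j\le p_0}s^j\xi^j/j!$.

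Thus $\exp\xi$ fixes $z$, and so lies in $P$. It also lies in the unipotent radical opposite to $P$. Hence $\xi=0$. ∎

The cocharacter $\gamma$ is a positive combination of the rays of the smallest closed face containing it. Since $\langle\gamma,\delta\rangle>0$, one of these rays is generated by some $\beta\in\mathfrak B$. Fix this $\beta$.

On each weight of $W\oplus\mathfrak g$, the cocharacter $\beta$ either vanishes or has the same sign as $\gamma$. In particular, $\beta$ fixes $Z^\circ$, is central in the Levi factor of $P$, and is nonnegative on $\mathfrak p$. We will use the following observation:
$$H^*(P,M)=0\quad\text{if all }\beta\text{-weights, or all }\gamma\text{-weights, of }M\text{ are negative.}\tag{5}$$
Indeed, the Hochschild complex of $M$ for the unipotent radical then has only negative weights. So it has no invariants under the corresponding central torus of the Levi factor.

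### Step 4. Local cohomology along $Y^\circ$

**Lemma 7.** *Let $E$ be a rational $P$-module whose $\beta$-weights are at most $g_\beta$. Then*
$$R\Gamma\big(P,\ E\otimes R\Gamma_{Y^\circ}(O,C(\mathcal O))\otimes\chi^{-1}\big)$$
*is negligible. It is zero if $E_\beta(\chi)$ is empty.*

*Proof.* Put $b_i=\langle\beta,\omega_i\rangle$. By Lemma 6, excision and the Künneth formula,
$$H^j_{Y^\circ}(O,\mathcal O)=N_0\otimes N_1.$$
Here $N_0$ involves only the variables with $b_i=0$, and $N_1$ has basis
$$\prod_{b_i>0}x_i^{a_i}y_i^{-c_i-1}\prod_{b_i<0}x_i^{-a_i-1}y_i^{c_i},\qquad a_i,c_i\ge0.$$
Such a monomial has $\beta$-weight $-\tau$, where $\tau=\sum|b_i|(a_i+c_i+1)$.

The operator
$$r(\beta)=-\sum b_ix_iy_i-\hbar\sum b_iy_i\frac\partial{\partial y_i}-\hbar\lambda(\beta)$$
acts only on the factor $N_1[\hbar]$ and preserves $\beta$-weights. Its first term raises polynomial degree. So it is triangular, with diagonal entries $\hbar(e-\lambda(\beta))$, where
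$$e=\sum_{b_i>0}b_i(c_i+1)+\sum_{b_i<0}|b_i|c_i,\qquad \eta_\beta^+\le e\le\tau-\eta_\beta^-.$$

The $\beta$-weights $u$ of $\Lambda\mathfrak g$ lie in $[-g_\beta,g_\beta]$. Consider the part of $N_1[\hbar]\otimes\Lambda\mathfrak g$ of weight
$$u-\tau\ge\langle\beta,\chi\rangle-g_\beta.\tag{6}$$
It has finite rank over $k[\hbar]$. On it, $\theta(\beta)$ is triangular with diagonal entries $\hbar(e-u-\lambda(\beta))$. Moreover,
$$\eta_\beta^+-g_\beta\ \le\ e-u\ \le\ \tau-u-\eta_\beta^-\ \le\ g_\beta-\eta^-_\beta-\langle\beta,\chi\rangle.$$
So $e-u\in E_\beta(\chi)$, and every diagonal entry is a nonzero scalar multiple of $\hbar$.

The operator $\theta(\beta)$ acts as zero on cohomology. By Cayley–Hamilton, a power of $\hbar$ therefore kills the cohomology of $C(N_0\otimes N_1)$ in the weights (6). The finite spectral sequence of local cohomology gives the same conclusion for $R\Gamma_{Y^\circ}(O,C(\mathcal O))$.

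Now tensor with $E\otimes\chi^{-1}$. In each cohomology group, the part of nonnegative $\beta$-weight is a $P$-submodule killed by a power of $\hbar$. The quotient has no $P$-cohomology, by (5). This proves negligibility.

If $E_\beta(\chi)$ is empty, no vector satisfies (6), and the complex is zero by (5). ∎

### Step 5. From $Y^\circ$ to $S$

Let $\mathcal N=\mathcal H_S^{\operatorname{codim}S}(\mathcal O)$. Since $S$ is smooth, this is the only nonzero local cohomology sheaf of $\mathcal O$ along $S$.

**Lemma 8.** *$\mathbf H(O,\mathcal N)$ is negligible. It is zero if $E_\beta(\chi)$ is empty.*

*Proof.* Put $F=G/P$ and $f=\dim F$. Let $\sigma:S\to F$ be the projection given by Lemma 6. For a finite set $I$, let $S_I\subset F^I\times O$ be the graph of $(\sigma,\dots,\sigma)$.

Let $\mathcal N_I$ be the unique nonzero local cohomology sheaf of $\omega_{F^I}\boxtimes\mathcal O$ along $S_I$, pushed forward to $O$. It is $G$-equivariant and has a flat connection. We have $\mathcal N_\emptyset=\mathcal N$. The trace $H^f(F,\omega_F)\to k$ gives equivariant horizontal maps $\mathcal N_I\to\mathcal N_{I\setminus\{i\}}$.

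Locally on $O$, the map $\sigma$ lands in an affine space in $F$ and extends to a neighbourhood of $S$. Subtract this extension from the affine coordinates to obtain relative coordinates $z_1,\dots,z_f$. Then, as $\mathcal O$-modules,
$$\mathcal N_I=\mathcal N\otimes\Delta^{\otimes I},\qquad\Delta=\bigoplus_{a\in\mathbb N^f}k\,z^{-a-1}dz,$$
and the trace maps are given by the residue $\Delta\to k$.

Fix $q\ge1$. Form the total complex of the cube $(\mathcal N_I)_{I\subset\{1,\dots,q\}}$, with $\mathcal N_I$ in degree $-|I|$. Its only cohomology sheaf is a sheaf $\mathcal R_q$ in degree $-q$, locally equal to $\mathcal N\otimes(\ker\operatorname{res})^{\otimes q}$. It suffices to treat the terms with $I\ne\emptyset$, and to show that $\mathbf H(O,\mathcal R_q)=0$ for large $q$.

*The terms with $I\ne\emptyset$.* Projection to one factor gives
$$F^I\times O=G\times_P(F^{|I|-1}\times O).$$
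The fibre of $S_I$ is $\{eP\}^{|I|-1}\times Y^\circ$. The differential of $C$ acts only in the $O$-direction, so restriction to this fibre is a map of complexes. It identifies $\mathbf H(O,\mathcal N_I)$, up to shift, with the complex of Lemma 7 for
$$E=\det(\mathfrak g/\mathfrak p)^*\otimes H^f_{\{eP\}}(F,\omega_F)^{\otimes(|I|-1)}.$$
The first factor has $\beta$-weight $g_\beta$. The others have nonpositive $\beta$-weights, as one sees in root coordinates on the big cell. So Lemma 7 applies.

*The sheaf $\mathcal R_q$.* Take $I=\{1,\dots,q\}$. Filter $\mathcal N_I$ by letting level $j\ge0$ consist of the sections killed by the $(j+1)$-st power of the ideal of $S_I$. The $j$-th graded piece is an equivariant bundle on $S$. Its restriction to $Y^\circ$ is
$$\mathcal O_{Y^\circ}\otimes\det(\mathfrak g/\mathfrak p)^*\otimes\det(W/Y)\otimes(\operatorname{Sym}^jQ^*)^*,\qquad Q=(\mathfrak g/\mathfrak p)^{\oplus(q-1)}\oplus W/Y.$$
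All $\gamma$-weights of $Q$ are at most $-1$. So sections over the preimage of an affine open subset of $Z^\circ$ have $\gamma$-weights at most $g_\gamma-j$.

By the local description, $\mathcal R_q$ meets the levels $j<q$ trivially. Choose $q>2g_\gamma+|\langle\gamma,\chi\rangle|$. Then the Čech cohomology on $Y^\circ$ of each graded piece of $\mathcal R_q\otimes\Lambda\mathfrak g\otimes\chi^{-1}$ has only negative $\gamma$-weights. By (5), each graded piece has no equivariant cohomology. Equivariant cohomology commutes with filtered unions, so $\mathbf H(O,\mathcal R_q)=0$. ∎

### Step 6. Conclusion

For each stratum there is an exact triangle
$$\mathbf H(O,\mathcal N)[-\operatorname{codim}S]\to\mathbf H(O,\mathcal O)\to\mathbf H(O\setminus S,\mathcal O).$$
Put $\mathbf K=\mathbf H(W^{ss},\mathcal O)$. By Lemmas 5 and 8, some $\hbar^m$ kills $H^i(\mathbf K)$ for $1\le i\le d+1$. If all $E_\beta(\chi)$ are empty, we may take $m=0$.

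Freeness of the action implies that $\mu$ is smooth along $\mu^{-1}(0)^{ss}$. So on $W^{ss}$, the complex $C(\mathcal O)/\hbar$ is the Koszul resolution of that locus, which is a $G$-torsor over $X$. Filtering by powers of $\hbar$ gives
$$\mathbf K\otimes^L_{k[\hbar]}k[\hbar]/\hbar^n\cong R\Gamma(X,\mathcal A^\hbar_\lambda(\chi)/\hbar^n).$$
Hence $\hbar^{2m}$ kills the higher cohomology of the right side, for every $n$. The case $m=0$, $n=1$ is the assertion about $L_\chi$.

Finally, let $\mathcal F_j$ be the filtration of $\mathcal A_\lambda(\chi)$. We have shown that the map
$$H^i(\mathcal F_j/\mathcal F_{j-2n})\to H^i(\mathcal F_{j+4m}/\mathcal F_{j+4m-2n})$$
is zero for $i>0$. The grading of $H^*(X,L_\chi)$ is bounded below, so completeness gives $R\Gamma(\mathcal F_{j'})=0$ for $j'\ll0$. Taking $n$ large shows that $H^i(\mathcal F_j)\to H^i(\mathcal F_{j+4m})$ is zero. Therefore
$$H^i(\mathcal A_\lambda(\chi))=\varinjlim_jH^i(\mathcal F_j)=0\qquad(i>0).\qquad∎$$

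## 5. Proofs of Theorem A and Corollary B

**Theorem A(1).** We have
$$\operatorname{Ext}^i(R_a,R_{a'})=H^i\big(\mathcal A_{\lambda+a\delta}((a'-a)\delta)\big).$$
By Theorem D, this vanishes for $i>0$ provided that, for all $\beta\in\mathfrak B$,
$$\lambda(\beta)\notin[\,\eta_\beta^+-g_\beta-a\delta_\beta,\ \ g_\beta-\eta^-_\beta-a'\delta_\beta\,].$$
For $|a|,|a'|\le\ell$, this interval lies in $I_\beta$. Apply Propositions 3 and 2. ∎

**Theorem A(2).** Let $\lambda'=\lambda-a\delta$ with $0\le a\le d$. Then $\lambda'(\beta)$ is not an integer at most $g_\beta-\eta_\beta^-$. By Theorem D, the left $\mathcal A_{\lambda'}$-modules $\mathcal A_{\lambda'+j\delta}(-j\delta)$ have no higher cohomology, for every $j\ge0$.

By (F3), every coherent $\mathcal A_{\lambda'}$-module is a quotient of a finite sum of these. Descending induction on the cohomological degree shows that all coherent $\mathcal A_{\lambda'}$-modules have no higher cohomology. Apply Proposition 4. ∎

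**Corollary B(1).** Necessity follows from Proposition 2(b) by duality. Conversely, $\mathcal A_{\lambda+\chi}$ generates its derived category, by Theorem A. Twisting by $-\chi$ shows that $\mathcal A_\lambda(\chi)^\vee$ generates $D^b(\operatorname{Coh}\mathcal A_\lambda)$. If $\mathcal A_\lambda(\chi)\in\langle\mathcal A_\lambda\rangle$, the same holds for its dual. So condition (b) of Proposition 2 holds. ∎

The remaining parts use the following count. Suppose $\delta$ is a positive multiple of $\delta_0$, and put $j_\beta=\langle\beta,\delta_0\rangle$. Assume that $j_\beta\le J$ and $I_\beta\subset[-\kappa j_\beta,\kappa j_\beta]$ for all $\beta\in\mathfrak B$.

For $p>J$, at most $\sum_{j=1}^J(2\kappa j+1)$ elements $c\in\mathbb F_p$ make $\lambda=c\delta_0$ violate (1). So some integral weight satisfies (1) whenever
$$p>(\kappa+1)J(J+1).\tag{7}$$

**Corollary B(2).** Apply (7) with $\delta_0=\delta$ and $\kappa=\ell+\max g_\beta$. ∎

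**Corollary B(3).** Our conventions are $G=\prod GL(v_i)$, $\delta_0=\prod\det$, $\lambda=\sum\lambda_i\operatorname{tr}$, and
$$V=\bigoplus_{i\to j}\operatorname{Hom}(k^{v_i},k^{v_j})\oplus\bigoplus_i\operatorname{Hom}(k^{v_i},k^{w_i}).$$
A point of $W$ is semistable exactly when the covectors obtained by composing paths of the doubled quiver with framing maps span each $(k^{v_i})^*$. So the action on the semistable locus is free. Products of determinants of such covectors have weight $\delta_0$ and generate $L_{\delta_0}$.

The nonzero weights of $V\oplus\mathfrak g$ have the form $\epsilon_a-\epsilon_b$ or $-\epsilon_a$. A line cut out by such weights is spanned by a vector with entries $0$ and $1$. So every $\beta\in\mathfrak B$ is such a vector. If it has $\alpha_i$ ones at vertex $i$, then
$$\lambda(\beta)=\alpha\cdot\lambda,\qquad\langle\beta,\delta_0\rangle=|\alpha|,\qquad g_\beta=\sum_i\alpha_i(v_i-\alpha_i)\le(n-1)|\alpha|.$$
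For $p=0$, both assertions now follow from Theorem A with $\delta=\delta_0$.

For $p>0$, the character $\delta=2n\delta_0$ is admissible. Take $J=n$ and $\kappa=2n\ell+n-1$. Then (7) becomes $p>n^2(n+1)(2\ell+1)$. This also implies $p>p_0$, because
$$p_0\le2n(\dim V+\dim G)\le2n(d+2n^2)\le n^2(n+1)(2\ell+1).\qquad∎$$

**Corollary B(4).** Here $p_0=0$ and $g_\beta=0$. Take the smooth parameter $\delta$ realizing $N$ in [St, §4.4]. The vertex monomials constructed there have weight $\delta$ and cut out the unstable locus, so $\delta$ is admissible.

A vertex expresses $\delta$ as a combination of at most $s$ weights $\omega_i$, with coefficients of absolute value at most $N$. Unimodularity gives $|\langle\beta,\omega_i\rangle|\le1$ for $\beta\in\mathfrak B$. Hence $\delta_\beta\le sN$. Apply (7) with $\kappa=\ell$ and $J=sN$. ∎

## References

- [AJ] H. H. Andersen, J. C. Jantzen, *Cohomology of induced representations for algebraic groups*, Math. Ann. 269 (1984).
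- [BFG] R. Bezrukavnikov, M. Finkelberg, V. Ginzburg, *Cherednik algebras and Hilbert schemes in characteristic p*, Represent. Theory 10 (2006).
- [BL] R. Bezrukavnikov, I. Losev, *Etingof conjecture for quantized quiver varieties*, arXiv:1309.1716.
- [BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).
- [BPW] T. Braden, N. Proudfoot, B. Webster, *Quantizations of conical symplectic resolutions I*, arXiv:1208.3863.
- [IMP] S. Ilangovan, V. B. Mehta, A. J. Parameswaran, *Semistability and semisimplicity in representations of low height in positive characteristic*, in *A Tribute to C. S. Seshadri* (2003).
- [J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.
- [K] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
- [La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
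- [L1] I. Losev, *On modular categories O for quantized symplectic resolutions*, arXiv:1712.07726.
- [L2] I. Losev, *Localization theorems for quantized symplectic resolutions*, arXiv:2103.11193.
- [MN1] K. McGerty, T. Nevins, *Derived equivalence for quantum symplectic resolutions*, arXiv:1108.6267.
- [MN2] K. McGerty, T. Nevins, *Compatibility of t-structures for quantum symplectic resolutions*, arXiv:1312.7180.
- [MW] M. McBreen, B. Webster, *Homological mirror symmetry for hypertoric varieties I*, arXiv:1804.10646.
- [Se] J.-P. Serre, *Sur la semi-simplicité des produits tensoriels de représentations de groupes*, Invent. Math. 116 (1994).
- [St] T. J. Stadnik, Jr., *On localization for quantum Hamiltonian reductions in arbitrary characteristic*, arXiv:1311.4473.
- [T] C. Teleman, *The quantization conjecture revisited*, arXiv:math/9808029.
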